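# An asymptotic formula for the number of 0-1 matrices with prescribed row and column sums

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Sigma(R,C)$ be the set of $m\times n$ matrices with 0-1 entries, row sums $R$, column sums $C$ and $N$ ones. We compute $|\Sigma(R,C)|$ with relative error $O(1/N)$, in terms of a concave maximization problem and a determinant. The only hypothesis is that the entries of the maximum entropy matrix stay away from 1, which holds, for example, if $r_ic_j\le(1-\delta)N$ for all $i,j$. Nothing else is assumed about the density, the ratio $m/n$ or the spread of the margins. A corollary is the asymptotic formula conjectured by Canfield and McKay for equal row sums and equal column sums. For arbitrary margins, we determine $|\Sigma(R,C)|$ within a factor of $e^{O(m+n)}$.

## 1. Introduction and main results

Counting 0-1 matrices with given line sums is the same as counting bipartite graphs with given degrees. The answer is also the normalizing constant of the uniform model for binary contingency tables.

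Let $R=(r_1,\dots,r_m)$ and $C=(c_1,\dots,c_n)$ be integer vectors with common sum $N$, where $0<r_i<n$ and $0<c_j<m$. Let $\Sigma(R,C)$ be the set of 0-1 matrices with these *margins*, assumed non-empty. Let $\mathcal P(R,C)$ be the polytope of matrices with these margins and entries in $[0,1]$. Rows and columns are called *lines*. We write $d_u$ for the prescribed sum of a line $u$, and $x_u$ for the restriction of a matrix $X$ to $u$.

Let $H(x)=-x\ln x-(1-x)\ln(1-x)$, extended to vectors and matrices by summing over entries. The *maximum entropy matrix* $Z=(z_{ij})$ maximizes $H$ on $\mathcal P(R,C)$. Barvinok [Ba10] proved that
$$(mn)^{-\gamma(m+n)}e^{H(Z)}\le|\Sigma(R,C)|\le e^{H(Z)}$$
for an absolute constant $\gamma$. We obtain sharper estimates from a different optimization problem.

**(1.1) The Bethe matrix.** For a vector $x$ with entries in $[0,1]$ and integer sum $r$, let
$$h(x)=\inf_{b>0}\Bigl(\ln e_r(b)-\sum_jx_j\ln b_j\Bigr),$$
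where $e_r$ is the elementary symmetric polynomial. This is the largest entropy of a random 0-1 vector with exactly $r$ ones and expectation $x$. Let
$$B(X)=\sum_u h(x_u)-H(X),\qquad \beta(R,C)=\max_{X\in\mathcal P(R,C)}e^{B(X)},$$
where the sum runs over all $m+n$ lines. We call the margins *$\delta$-tame* if $z_{ij}\le1-\delta$ for all $i,j$.

**(1.2) Lemma.** *The function $B$ is concave. If $r_ic_j\le(1-\delta)N$ for all $i,j$, then the margins are $\delta$-tame. If the margins are $\delta$-tame and $N\ge N_0(\delta)$, then $B$ has a unique maximum point $P=(p_{ij})$, and*
$$p_{ij}\asymp r_ic_j/N,\qquad 1-p_{ij}\asymp1,$$
*with constants depending on $\delta$ only.*

We call $P$ the *Bethe matrix*. For a cell $e=(i,j)$ let $v_e=p_e(1-p_e)$, and let $V=\sum_ev_e$. On each line $u$, consider the random vector that attains the entropy $h(p_u)$. We define two $mn\times mn$ matrices indexed by cells. If $e\ne f$ lie in one row, let
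$$K_1(e,f)=-\operatorname{Cov}(X_e,X_f)/v_e,$$
where $X$ is the random vector of that row. All other entries of $K_1$ are 0. We define $K_2$ in the same way from the columns. Both matrices are stochastic: they describe the horizontal and the vertical move of a random rook. Let $\Delta$ be the product of the non-zero eigenvalues of $I-K_1K_2$.

Our main result is as follows.

**(1.3) Theorem.** *For every $\delta>0$ there are $N_0$ and $\gamma$ such that all $\delta$-tame margins with $N\ge N_0$ satisfy*
$$|\Sigma(R,C)|=\beta(R,C)\sqrt{\frac{2\pi V}{\Delta}}\,(1+\epsilon),\qquad|\epsilon|\le\frac\gamma N.$$
*Moreover, $V\asymp N$ and $\Delta\asymp1$.*

Exchanging zeros and ones covers the case where all $z_{ij}\ge\delta$. The order of the error is optimal: for $n=2$, $r_i=1$ and $c_1=c_2=m/2$, Stirling's formula gives $\epsilon=-1/(4N)+O(N^{-2})$.

**(1.4) Corollary.** *Let $r_i=r$ and $c_j=c$ for all $i,j$. Then, uniformly in $m,n,r,c$,*
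$$|\Sigma(R,C)|=\frac{\binom nr^m\binom mc^n}{\binom{mn}N}\Bigl(\frac{m-1}m\Bigr)^{\frac{m-1}2}\Bigl(\frac{n-1}n\Bigr)^{\frac{n-1}2}\exp\Bigl\{\frac12+O\Bigl(\frac1N+\frac1{mn-N}\Bigr)\Bigr\}.$$

Our second theorem needs no hypothesis on the margins.

**(1.5) Theorem.** *Let $V_u=\sum_{e\in u}z_e(1-z_e)$ and $\alpha^*=e^{H(Z)}\prod_u(1+V_u)^{-1/2}$. There is an absolute constant $\gamma$ such that, for all margins,*
$$\gamma^{-(m+n)}\alpha^*\le\beta(R,C)\le|\Sigma(R,C)|\le\gamma^{m+n}\alpha^*.$$

The middle inequality is known [AO17], [SV19]. An exponential gap between $\beta$ and $|\Sigma|$ can occur. Take the margins of a matrix with $k$ diagonal $2\times2$ identity blocks, ones above them and zeros below them. Then $|\Sigma|=2^k$ and $\beta=1$.

## 2. Comparisons with the literature

**(2.1) Bounds for all margins.** Gurvits [Gu15] improved the lower bound of [Ba10]; see also [B+23]. In his bound, a line of length $k$ and sum $d$ costs a factor of order $(d(k-d)/k)^{1/2}$, while the upper bound is still $e^{H(Z)}$. For dense square margins the two bounds differ by $e^{\Theta(n\ln n)}$. Theorem 1.5 identifies the cost of each line up to a constant factor.

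**(2.2) Asymptotic formulas.** Formulas with relative error $o(1)$ were known in the following ranges:

- $\max r_i\cdot\max c_j=o(N^{2/3})$, by Greenhill, McKay and Wang [G+06];
- nearly equal margins of moderate density, with restrictions on $m/n$, by Liebenau and Wormald [LW23];
- nearly equal dense margins, by Canfield, Greenhill and McKay [C+08];
- $m\asymp n$ and $\delta\le z_{ij}\le1-\delta$, by Barvinok and Hartigan [BH13], from whom we borrow the word "tame".

In each of these ranges the margins are tame in our sense, possibly after exchanging zeros and ones. Canfield and McKay [CM05] proved the formula of Corollary 1.4, with error $o(1)$, in two ranges, and conjectured that it holds at all densities. For non-bipartite graphs, Isaev and McKay [IM25] obtained expansions to arbitrary precision when the degrees are of the same order and at least a power of the number of vertices.

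**(2.3) The method.** The function $B$ is the Bethe approximation; see [Vo13] for the case of permanents. Our starting point is a form of the loop series of Chertkov and Chernyak [CC06]. Determinant corrections of a similar kind appear in [MT12] for graph covers and in [Mc14] for permanents.

We include $|\Sigma|/\beta$ in an analytic family $W(\rho)$, removing a rotational symmetry by a Faddeev–Popov type insertion. We then compute the first $\varepsilon N$ Taylor coefficients of $W$ and continue analytically to $\rho=1$. This resembles Barvinok's interpolation method [Ba16], but a crude upper bound on $|W|$ takes the place of a zero-free region.

**(2.4) An open question.** We do not obtain an asymptotic formula when $Z$ has both entries near 0 and entries near 1. For such margins we prove only Theorem 1.5. It would be interesting to know for which of them the formula of Theorem 1.3 remains valid.

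In the rest of the paper, $\gamma$ and $\varepsilon$ denote large and small positive constants that may change from line to line. Unless stated otherwise, they and the constants in $O$, $\lesssim$, $\asymp$ depend on $\delta$ only. We write $[x^a]F$ for the coefficient of $x^a$ in $F$.

## 3. Preliminaries: a single line

Let $0<r<n$ and $b_1,\dots,b_n>0$. Let $X$ be the indicator vector of an $r$-subset $S$ chosen with probability $b^S/e_r(b)$, where $b^S=\prod_{j\in S}b_j$. Let $p=\mathbf EX$, let $v_j=p_j(1-p_j)$, and let $\Gamma$ be the covariance matrix of $X$.

We use standard facts on exponential families. Every $p\in(0,1)^n$ with sum $r$ arises from a vector $b$ that is unique up to scaling, and $X$ has entropy $h(p)$. On the hyperplane of vectors with sum $r$, the function $h$ has gradient $-\ln b$ and Hessian $-\Gamma^{-1}$.

We *normalize* $b$ by $e_{r-1}(b)=e_r(b)$. Let $p'$ be the expectation obtained with $r-1$ in place of $r$, and let $q_j=b_j/(1+b_j)$. Let $\tau$ be the probability that independent Bernoulli variables with means $q_j$ have sum $r$.

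**(3.1) Lemma.** *With absolute constants:*

1. *$p_j=b_j(1-p_j')$ and $p_j'\le q_j\le p_j$. In particular, $p_j\le b_j\le p_j/(1-p_j)$.*
2. *$e_l(b)\le e_r(b)$ for all $l$, and $e^{h(p)-H(p)}\ge\tau\gtrsim(1+\sum_j v_j)^{-1/2}$.*
3. *$-\Gamma_{jk}\ge v_jv_k/r$ for $j\ne k$.*

*Proof.* Let $e_l'$ be $e_l$ with $b_j$ omitted. Then $p_j=b_je'_{r-1}/e_r$ and $1-p_j'=e'_{r-1}/e_{r-1}$, which gives the identity in (1). The normalization reads $e'_{r-1}-e'_r=b_j(e'_{r-1}-e'_{r-2})$. By log-concavity the two sides cannot both be negative. So both are non-negative, which means $p_j'\le q_j\le p_j$.

Log-concavity also shows that $r$ is a mode of the Bernoulli sum. Since $\sum_j|p_j-q_j|\le1$, the variance of that sum is at most $1+\sum_j v_j$. Chebyshev's inequality now bounds $\tau$ from below. The relative entropy of $X$ with respect to independent Bernoulli variables is $-\ln\tau$ if their means are $q$. It is smallest, and equal to $H(p)-h(p)$, if their means are $p$. This proves (2).

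Let $P_{ab}=\Pr\{X_j=a,X_k=b\}$. Newton's inequalities give $P_{11}P_{00}\le(1-1/r)P_{10}P_{01}$. Hence $-\Gamma_{jk}=P_{10}P_{01}-P_{11}P_{00}\ge P_{10}P_{01}/r$. In particular $\Gamma_{jk}\le0$, so $P_{10}\ge p_j(1-p_k)$ and $P_{01}\ge p_k(1-p_j)$. ∎

Let $\phi_j(x)=1-q_j+q_jx$ and $\psi_j(x)=q_j(1-p_j)x-p_j(1-q_j)$, and define
$$A(t,\sigma)=\tau^{-1}[x^r]\;e^{r\sigma(x-1)}\prod_j\bigl(\phi_j(x)+t_j\psi_j(x)\bigr).$$
Then $A(t,0)=\mathbf E\prod_j(1+t_j(X_j-p_j))$. Also $A(0)=1$ and, by the normalization, $\nabla A(0)=0$.

Let $\mathcal M$ delete from a power series all monomials divisible by some $t_j^2$. Put $f=\mathcal M\ln A$, so that $A=\mathcal Me^f$. At the origin,
$$\partial_{t_j}\partial_{t_k}f=\Gamma_{jk}\quad(j\ne k),\qquad\partial_{t_j}\partial_\sigma f=r(p_j'-p_j).\tag{3.1.1}$$

**(3.2) Lemma.** *Suppose that all $p_j\le1-\delta$. Differentiate $f$ once in each $t_j$ with $j\in S$, and $d-|S|$ times in $\sigma$. At the origin, the absolute value of the result is at most*
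$$\gamma^dd!\;r\prod_{j\in S}(p_j/r).$$
*In particular, $p_j-p_j'\lesssim p_j/r$ and $q_j=p_j(1+O(p_j/r))$.*

*Proof.* Consider the complex ball $|\sigma|+\sum_j p_j|t_j|/r\le\epsilon_0$. For a small constant $\epsilon_0$, we construct on it an analytic function $\hat A$ without zeros such that $\mathcal M\hat A=A$ and $|\hat A|\le e^{O(r)}$.

Since $|\psi_j|\lesssim p_j$ for $|x|\le2$, Cauchy's formula gives $|A|\le e^{O(r)}$ on the ball of radius 1. So for $r$ below any given constant $r_0$ we can take $\hat A=A$.

For $r>r_0$, write $A$ as an integral over $x=e^{i\vartheta}$. On a short fixed arc $|\vartheta|\le\vartheta_0$, replace $\phi_j+t_j\psi_j$ by $\phi_j\exp(t_j\psi_j/\phi_j)$. This defines $\hat A$, and $\mathcal M\hat A=A$. Off the arc, the integrand is at most $e^{-\varepsilon\vartheta_0^2r+O(\epsilon_0r)}$ in absolute value. On the arc it equals $e^{rg(\vartheta)}$, where $g$ is analytic in a fixed disc and
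$$g(\vartheta)=-a\vartheta^2/2+O(|\vartheta|^3+\epsilon_0+1/r),\qquad a=\frac1r\sum_j q_j(1-q_j)\asymp1.$$
So $g$ has a non-degenerate critical point $\vartheta_*$, with $\vartheta_*$ and $g(\vartheta_*)$ both $O(\epsilon_0+1/r)$. By the saddle point method, the arc contributes
$$e^{rg(\vartheta_*)}\bigl(-2\pi/rg''(\vartheta_*)\bigr)^{1/2}(1+O(1/r)).$$
This dominates the rest of the integral if $\epsilon_0$ and $1/r_0$ are small. Hence $\hat A\ne0$.

By the Borel–Carathéodory inequality, $|\ln\hat A|\lesssim r$ on the ball of radius $\epsilon_0/2$. We have $f=\mathcal M\ln\hat A$. It remains to apply Cauchy's estimate with radius $\epsilon_0r/(2dp_j)$ for each $t_j$, $j\in S$, and radius $\epsilon_0(d-|S|)/(2d)$ for $\sigma$. The last two assertions follow from (3.1.1) and Lemma 3.1(1). ∎

## 4. Proof of Theorem 1.5

Let $F$ and $G$ be multi-affine real stable polynomials with non-negative coefficients $F_S$ and $G_S$. Theorem 1.1 of [AO17] states that, for every vector $x$ with entries in $[0,1]$,
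$$\sum_SF_SG_S\ge e^{-H(x)}\inf_{y>0}\frac{F(y)}{y^x}\,\inf_{y>0}\frac{G(y)}{y^x}.$$
Taking $F=\prod_ie_{r_i}(y_{i1},\dots,y_{in})$ and $G=\prod_je_{c_j}(y_{1j},\dots,y_{mj})$ gives $|\Sigma|\ge\beta$. Next,
$$\ln\beta\ge B(Z)=H(Z)+\sum_u\bigl(h(z_u)-H(z_u)\bigr).$$
Deleting the entries equal to 0 or 1 and applying Lemma 3.1(2) to each line, we get the first inequality of the theorem.

For the last inequality, let $X$ have independent Bernoulli entries with means $z_e$. A cell with $z_e\in\{0,1\}$ is constant on $\mathcal P(R,C)$. Theorem 2.5 of [Ba10], applied to the other cells, gives $\Pr\{X=D\}=e^{-H(Z)}$ for all $D\in\Sigma$. By Fourier inversion,
$$|\Sigma|e^{-H(Z)}\le\int\exp\Bigl\{-\sum_{ij}z_{ij}(1-z_{ij})\bigl(1-\cos(\vartheta_i+\vartheta_j)\bigr)\Bigr\}\prod_u\frac{d\vartheta_u}{2\pi}.$$
Order the lines by independent uniform times $t_u\in[0,1]$. Let $S_u$ be the sum of $z_e(1-z_e)$ over the cells where $u$ meets an earlier line. Integrate from the last line to the first. By Hölder's inequality, the line $u$ contributes at most
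$$\int e^{-S_u(1-\cos\vartheta)}\frac{d\vartheta}{2\pi}\lesssim(1+S_u)^{-1/2}.$$
Given $t_u$, the variable $S_u$ has mean $a=t_uV_u$ and variance at most $a/4$. By Chebyshev's inequality,
$$\mathbf E\bigl(\ln(1+S_u)\mid t_u\bigr)\ge\ln(1+a/2)-\tfrac12\ge\ln(1+V_u)+\ln(t_u/2)-\tfrac12.$$
Hence some order has $\sum_u\ln(1+S_u)\ge\sum_u\ln(1+V_u)-O(m+n)$. ∎

## 5. Proof of Lemma 1.2

We have $B(X)=\sum_u\bigl(h(x_u)-\frac12H(x_u)\bigr)$. For one line, let $D$ be the diagonal part of $\Gamma$. The rows of $\Gamma$ sum to 0, so
$$y^T(2D-\Gamma)y=\sum_{j<k}|\Gamma_{jk}|(y_j+y_k)^2.$$
Hence the Hessian $-\Gamma^{-1}+\frac12D^{-1}$ is negative semidefinite, and negative definite if the line has at least three cells. In particular, $B$ is concave.

Under either hypothesis of the lemma, $\mathcal P(R,C)$ has an interior point, obtained by mixing $Z$ with $(r_ic_j/N)$. So $z_{ij}=x_iy_j/(1+x_iy_j)$ for some $x_i,y_j>0$, by [Ba10, Lemma 1.3]. If $x_1$ and $y_1$ are the largest, then $z_{11}z_{ij}\le z_{1j}z_{i1}$. Summing over $i,j$ gives $\max z_{ij}=z_{11}\le r_1c_1/N$. This proves the second assertion.

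From now on the margins are $\delta$-tame, $N$ is large, and $w_u=d_u/N$. The letters $i$ and $j$ always refer to rows and columns respectively. Since $z_{ij}\asymp x_iy_j$, summation gives $z_{ij}\asymp r_iw_j$. Transposing if necessary, we have
$$\max_iw_i\cdot\max_jw_j\lesssim1/N,\qquad\max_iw_i\lesssim N^{-1/2}.\tag{5.1}$$
If $S$ is a set of at most $r_i$ columns, then $\sum_{j\notin S}z_{ij}\ge\delta r_i$. Therefore
$$\sum_{j\notin S}w_j\gtrsim1.\tag{5.2}$$

*Step 1: fitting the column sums.* Fix a matrix $\Lambda=(\lambda_{ij})$ with entries in $[1,2]$, and let
$$\Psi(t)=\sum_i\ln e_{r_i}\bigl((\lambda_{ij}r_iw_je^{t_j})_j\bigr)-\sum_jc_jt_j.$$
Then $\Psi(0)\le\gamma N$. By Lemma 3.1(2), $\ln e_r(b)\ge\sum_j x_j\ln(b_j/x_j)-O(r)$ for every $x\in[0,1]^n$ with sum $r$. We apply this to row $i$ with $x_j=z_{ij}+\varepsilon r_iw_j\sigma_j$, where $|\sigma_j|\le1$ and $\sum_j w_j\sigma_j=0$. Optimizing over $\sigma$ gives
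$$\Psi(t)\ge\varepsilon N\min_a\sum_jw_j|t_j-a|-\gamma N.$$
The function $\Psi$ does not change when a constant is added to $t$. So it has a minimum point $t$ with $\max_j t_j=0$, and $\sum_j w_j|t_j-a|=O(1)$ for some $a$.

Let $\eta_j=w_je^{t_j}$. Give row $i$ the normalized weights $b_{ij}=\xi_i\lambda_{ij}\eta_j$, and let $p_{ij}$ be the resulting expectations. Since $\nabla\Psi(t)=0$, the matrix $P=P(\Lambda)$ lies in $\mathcal P(R,C)$. It maximizes the strictly concave function $\sum_ih(x_i)+\sum_{ij} x_{ij}\ln\lambda_{ij}$, so it depends continuously on $\Lambda$.

*Step 2: bounds on $P(\Lambda)$.* Choose $k$ with $t_k=0$, and a row $i$ with $p_{ik}\le z_{ik}$. By Lemma 3.1(1), $b_{ik}\lesssim r_iw_k$, so $\xi_i\lesssim r_i$ for this row. In every row,
$$r_i\le\sum_jb_{ij}\le2\xi_i\sum_j\eta_j.$$
Hence $\sum_j\eta_j\gtrsim1$. This forces $a=O(1)$, and so $\sum_j w_j|t_j|=O(1)$. The same inequality shows that $\xi_i\ge r_i/2$ in every row.

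By (5.2) and Markov's inequality, $\sum_{j\notin S}b_{ij}\gtrsim\xi_i$ whenever $|S|\le r_i$. We use the identity
$$re_r(b)=\sum_{|S|=r-1}b^S\sum_{j\notin S}b_j.$$
Together with the normalization, it gives $\xi_i\lesssim r_i$. Applied with $b_{ij}$ omitted, it gives $e'_{r_i-1}\lesssim e'_{r_i}$. Hence $p_{ij}/(1-p_{ij})\lesssim b_{ij}\lesssim1$. Thus $1-p_{ij}\asymp1$ and $p_{ij}\asymp b_{ij}\asymp r_iw_je^{t_j}$. Summing over $i$ gives $e^{t_j}\asymp1$.

*Step 3: a fixed point.* In each column, let $b^*_{ij}$ be the normalized weights with expectations $p_{ij}$. By Lemmas 3.1(1) and 3.2,
$$\lambda^*_{ij}:=\frac{p_{ij}}{(1-p_{ij})b^*_{ij}}\in[1,\,1+O(w_i)].$$
By (5.1), the continuous map $\Lambda\mapsto\Lambda^*$ takes $[1,2]^{mn}$ to itself. By Brouwer's theorem it has a fixed point. There
$$b_{ij}b_{ij}^*\frac{1-p_{ij}}{p_{ij}}=\xi_i\eta_j,\qquad b_{ij}=\xi_i\eta_j\bigl(1+O(N^{-1/2})\bigr).\tag{5.3}$$
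The first equation says that $P$ is a critical point of $B$ on $\mathcal P(R,C)$. Since $m\ge3$ by (5.1), the Hessian of $B$ is negative definite there. So $P$ is the unique maximum point. ∎

## 6. An analytic family

We apply Section 3 to each line $u$ of the Bethe matrix. This gives $\tau_u$, $q_{u,e}$, $\phi_{u,e}$, $\psi_{u,e}$, $A_u$ and $f_u$. Let $\rho$ be a complex parameter and let $\theta=\rho^2$. With one variable $x_u$ for each line, we put
$$J_e=\phi_{i,e}(x_i)\phi_{j,e}(x_j)+\frac\theta{v_e}\psi_{i,e}(x_i)\psi_{j,e}(x_j)\quad\text{for } e=(i,j),$$
$$\zeta_1=\sum_iw_i(x_i-1),\qquad\zeta_2=\sum_jw_j(x_j-1).$$
Let $\kappa>0$ be a small constant, and let $x^d=\prod_u x_u^{d_u}$. Define
$$Y(\rho,s)=\Bigl(\prod_u\tau_u^{-1}\Bigr)[x^d]\;e^{-\kappa N(s-\rho\zeta_1)(s-\rho\zeta_2)}\prod_eJ_e,$$
$$W(\rho)=2\kappa N\int_{-1}^\infty(1+s)Y(\rho,s)\,ds.$$
Let $W^*(\rho)$ be the same integral taken over all of $\mathbb R$. Both functions are entire.

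**(6.1) Lemma.** $W(1)=|\Sigma(R,C)|/\beta(R,C)$.

*Proof.* For $\rho=1$ we have
$$J_e=\frac{(1-q_{i,e})(1-q_{j,e})}{1-p_e}+\frac{q_{i,e}q_{j,e}}{p_e}x_ix_j.$$
So only those monomials of the exponential factor contribute that have equal degrees in the row variables and in the column variables. Let $k=\kappa N$ and $U=(1+\zeta_1)(1+\zeta_2)$. After integration over $a=1+s$, these monomials sum to
$$e^{-kU}\sum_{l\ge0}\frac{U^l}{l!^2}\int_0^\infty2ka\,e^{-ka^2}(ka)^{2l}\,da=1.$$
Therefore
$$W(1)=\sum_{D\in\Sigma}\frac{\prod_u\mu_u(D)}{\prod_ep_e^{D_e}(1-p_e)^{1-D_e}},$$
where $\mu_u(D)$ is the probability that the random vector of line $u$ agrees with $D$. The logarithm of a summand is an affine function of $D$. By (5.3) it is constant on $\mathcal P(R,C)$, and its value at $P$ is $-B(P)$. ∎

We call the variables of $A_u$ the *ports* of $u$. There is one *cell port* for each cell of $u$, and one *extra port* $\sigma_u$. The *crossing line* of a cell port is the other line through its cell. We give a cell port $a$ the weight $\omega_a=w_{u'}$, where $u'$ is its crossing line, and an extra port the weight 1. By Lemma 3.2,
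$$|\partial_{a_1}\cdots\partial_{a_l}f_u(0)|\le\gamma^ll!\;Nw_u\,\omega_{a_1}\cdots\omega_{a_l}.\tag{6.2}$$

Let $t$ be the vector of all ports. Put $A=\prod_u A_u$ and $f=\sum_u f_u$, and let $Q$ be the Hessian of $f$ at 0. We also need the following objects.

- $M_0$ is the symmetric matrix with entry $1/v_e$ between the two ports of each cell $e$, and zeros elsewhere.
- $g$ is the vector equal to $\sqrt{\kappa/2N}$ at the extra ports of rows, to $-\sqrt{\kappa/2N}$ at the extra ports of columns, and to 0 elsewhere.
- $M=M_0+gg^T$.
- $y$ is the vector equal to $1/(2N)$ at all extra ports and to 0 elsewhere.

Integration over $s\in\mathbb R$ turns the exponential factor into
$$2\sqrt{\pi\kappa N}\,\Bigl(1+\frac{\rho(\zeta_1+\zeta_2)}2\Bigr)e^{\theta\kappa N(\zeta_1-\zeta_2)^2/4}.$$
Differentiating $A_u$ in $\sigma_u$ inserts the factor $d_u(x_u-1)$, and $A$ is affine in each cell port. Hence, as power series in $\rho$,
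$$W^*(\rho)=2\sqrt{\pi\kappa N}\,(1+\rho\,y\cdot\partial)\exp\bigl(\tfrac\theta2\,\partial^TM\partial\bigr)A\,\Big|_{t=0}.\tag{6.3}$$

## 7. The Taylor expansion

Let $L=(I-\theta MQ)^{-1}$, $G=\theta LM$ and $\tilde A=Ae^{-t^TQt/2}$. We use the identity of formal series
$$e^{\frac\theta2\partial^TM\partial}\bigl(e^{t^TQt/2}\tilde A\bigr)(t)=\det(I-\theta MQ)^{-1/2}\,e^{t^TQLt/2}\,\bigl(e^{\frac12\partial^TG\partial}\tilde A\bigr)(Lt).$$
For positive definite $M$ and polynomial $\tilde A$, it follows by completing the square in a Gaussian integral. It holds in general because the coefficients of both sides are polynomials in the data. So (6.3) becomes
$$W^*(\rho)=\frac{2\sqrt{\pi\kappa N}}{\sqrt{\det(I-\theta MQ)}}\sum_{k\ge0}T_k,\qquad T_k=\bigl(1+\rho\,(Ly)\cdot\partial\bigr)\frac{(\partial^TG\partial)^k}{2^kk!}\tilde A\,\Big|_{t=0}.\tag{7.0}$$
Here $T_0=1$, and $T_k$ is divisible by $\theta^k$.

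Below, $\|\cdot\|$ is the $\ell^\infty$ norm or the corresponding operator norm. In the statements of the next two lemmas, the constants also depend on $\kappa$.

**(7.1) Lemma.** *For every sufficiently small $\kappa$ there is a convex neighborhood $\Omega$ of $[0,1]$ in $\mathbb C$, depending only on $\delta$ and $\kappa$, such that for $\rho\in\Omega$*
$$\|L\|=O(1),\qquad|\det(I-\theta MQ)|\asymp1,\qquad G=\theta M_0+\theta^2M_0QM_0+O(1/N),$$
*where the last estimate is entrywise. Moreover, $\det(I-MQ)=2\kappa N\Delta/V$.*

*Proof.* By (6.2), $\sum_{a,a'}|Q_{aa'}|\lesssim N$ and $\|MQ\|\lesssim1$. By (3.1.1), the matrix $M_0Q$ acts on the cell ports as $-\left(\begin{smallmatrix}0&K_2\\K_1&0\end{smallmatrix}\right)$. Its rows at the extra ports are zero.

Let $\mathbf n$ be the vector equal to $1$ at the cell ports of rows, $-1$ at the cell ports of columns, and 0 at the extra ports. By (3.1.1),
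$$M_0Q\mathbf n=\mathbf n,\qquad\mathbf n^TQ\mathbf n=-2V,\qquad g^TQ\mathbf n=-\sqrt{2\kappa N}.$$

Let $K=K_1K_2$. By Lemmas 3.1(3) and 3.2, the entry of $K$ from $(i,j)$ to $(i',j')$ is of order $w_{i'}w_{j'}$ if $i\ne i'$ and $j\ne j'$. Otherwise it is 0. By (5.1) and (5.2), the corresponding entry of $K+K^2$ is $\gtrsim w_{i'}w_{j'}$ whenever $i'\ne i$. So any two rows of the stochastic matrix $(K+K^2)/2$ overlap in mass at least $\varepsilon$. Hence this matrix contracts the oscillation of a vector by the factor $1-\varepsilon$.

It follows that 1 is a simple eigenvalue of $K$. It also follows, from the identity
$$I-\tfrac12(\theta^2K+\theta^4K^2)=(I+\tfrac12\theta^2K)(I-\theta^2K),$$
that $\operatorname{osc}x\lesssim\|(I-\theta^2K)x\|$ for all real vectors $x$ and all $\theta\in[0,1]$.

Let $\theta\in[0,1]$ and suppose that $(I-\theta MQ)x=b$. In this paragraph the constants do not depend on $\kappa$. We have
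$$(I-\theta M_0Q)x=b',\qquad\text{where } b'=b+\theta g\,g^TQx.$$
Let $x_1$ and $x_2$ be the parts of $x$ at the cell ports of rows and of columns. Then $x_1+\theta K_2x_2$, $x_2+\theta K_1x_1$ and the remaining part of $x$ are all $O(\|b'\|)$. So $(I-\theta^2K)x_2=O(\|b'\|)$. By the oscillation bound, $x=\lambda\mathbf n+O(\|b'\|)$ for some scalar $\lambda$. Substituting this into the definition of $b'$ gives, for small $\kappa$,
$$\|b'\|\lesssim\|b\|+\kappa|\lambda|.$$
Multiplying the equation on the left by $\mathbf n^TQ$ gives
$$\bigl((1-\theta)V+\theta\kappa N\bigr)|\lambda|\lesssim N\|b\|+\bigl((1-\theta)N+\theta\kappa N\bigr)\|b'\|.$$
Since $V\asymp N$, we get $|\lambda|\lesssim\|b\|/\kappa+\|b'\|$. For small $\kappa$, these estimates give $\|x\|\lesssim\|b\|/\kappa$.

Thus $L$ is bounded for $\rho\in[0,1]$. By the Neumann series, it is bounded in a fixed neighborhood $\Omega$.

Next, $LM=M+\theta MQM+\theta^2LMQMQM$. The entries of $gg^T$ are $O(1/N)$. So are those of $M_0QM_0QM_0$, whose non-zero entries have the form $K_1K_2(e,f)/v_f$ or $K_2K_1(e,f)/v_f$. This entrywise bound is preserved under left multiplication by $L$ or $MQ$, and under right multiplication by $QM$. The estimate of $G$ follows. Since $\operatorname{tr}M_0Q=\operatorname{tr}(M_0Q)^2=0$, we also get
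$$\frac d{d\theta}\ln\det(I-\theta MQ)=-\operatorname{tr}LMQ=O(1).$$

Finally, for $0\le\theta<1$,
$$\det(I-\theta MQ)=\det(I-\theta^2K)\,\bigl(1-\theta g^TQ(I-\theta M_0Q)^{-1}g\bigr).$$
As $\theta\to1$, the first factor is asymptotic to $2(1-\theta)\Delta$. The matrix $(1-\theta)(I-\theta M_0Q)^{-1}$ tends to the spectral projection $\mathbf n\mathbf n^TQ/(\mathbf n^TQ\mathbf n)$. Hence the product tends to $2\kappa N\Delta/V$. ∎

**(7.2) Lemma.** *For $\rho\in\Omega$ and $1\le k\le N$, we have $|T_k|\le\gamma^k(k/N)^{\lceil k/64\rceil}$.*

*Proof.* A *node* of degree $d\ge2$ is an ordered list of $d$ ports of one line, in which no cell port is repeated. We call the members of the list *legs*. The value of the node is the corresponding derivative of $f$ at 0, divided by $d!$.

We expand $\tilde A=\mathcal M(e^f)\,e^{-t^TQt/2}$ as a sum over ordered lists of $l$ nodes, with the factor $1/l!$. Each node of degree 2 is marked as coming from the first factor or, with a minus sign, from the second. The nodes from the first factor must have no cell port in common. If a node of degree 2 shares no cell port with any other node, then its two markings cancel. So we keep only the lists in which *every node of degree 2 shares a cell port with another node*.

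Now $T_k$ is a sum over such lists with $2k$ or $2k+1$ legs, and over the ways to form $k$ disjoint pairs of legs. A pair $a,a'$ contributes $G_{aa'}$. The unpaired leg, if there is one, contributes an entry of $\rho Ly$, which is $O(1/N)$. Let $k'\in\{k,k+1\}$ be the number of these factors. By Lemma 7.1, $|G_{aa'}|$ is at most a sum of terms of three types:

1. $\gamma/(N\omega_a\omega_{a'})$, present if $a$ and $a'$ are the two ports of one cell;
2. $\gamma/(N\omega_a)$, present if $a$ and $a'$ are distinct cell ports with the same crossing line;
3. $\gamma/N$, always present.

We fix a *shape*, which records the degrees and markings of the nodes, which nodes lie in rows, which legs are extra ports, the pairing, and the type of each pair. For a given $l$ there are at most $\gamma^kk^k$ shapes.

Consider the following independent random rows and columns, each with distribution $w$, which we call *variables*. Each node has a variable, which is its line. In a pair of type 1, the crossing line of each leg is the line of the other leg's node. The two legs of a pair of type 2 share one new variable as their crossing line. Every other leg at a cell port has a new variable of its own.

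Let $\mathbf p$ be the probability that the resulting ports satisfy all the restrictions above. By (6.2), the sum over all ports with the given shape is at most $\gamma^kN^{l-k'}\mathbf p$. Since $k^l/l!\le e^k$, the shapes with $l$ nodes contribute at most $\gamma^k(k/N)^{k'-l}$ times the largest of their values of $\mathbf p$.

Let $\ell$ be the number of legs at nodes of degree at least 3. Then $k'-l\ge\ell/6$. This gives the required bound for the shapes with $\ell\ge k/9$.

Suppose that $\ell<k/9$. A *collision* is a pair of legs at the same cell port. In an allowed configuration, colliding legs lie in different nodes. Their crossing lines are also different variables: otherwise they would form a pair of type 2, or their partners would repeat a port inside one node. So a collision equates two row variables and two column variables, all four distinct. By (5.1), this event has probability $\sum_iw_i^2\sum_jw_j^2\lesssim1/N$.

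Take a maximal family of collisions with disjoint sets of variables, and let $\nu$ be its size. A variable attached to a node of degree $d$ is used by at most $2d$ legs, and any other variable by at most two. So at most $16\nu+2\ell$ legs use a variable of the family. By maximality, no two of the other legs collide. Hence at most $32\nu+4\ell$ legs take part in collisions.

Each node of degree 2 has such a leg, and there are at least $k-\ell/2$ nodes of degree 2. It follows that $\nu\ge\nu_0:=\lceil k/64\rceil$. Collisions with disjoint sets of variables are independent, so
$$\mathbf p\le\frac{(2k+1)^{2\nu_0}}{\nu_0!}\Bigl(\frac\gamma N\Bigr)^{\nu_0}\le\Bigl(\frac{\gamma' k}N\Bigr)^{\nu_0}$$
for a constant $\gamma'$. Summing over $l\le k$ completes the proof. ∎

## 8. A crude upper bound

In this section we consider a sequence of $\delta$-tame margins with $N\to\infty$, and constants may depend on the sequence. We assume that one of the following holds:

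- **Case A:** $\max_jw_j\to0$.
- **Case B:** $\max_jw_j\gtrsim1$. By (5.1), all $r_i$ are then bounded and $m\asymp N$.

**(8.1) Lemma.** *For every sufficiently small $\kappa$ there are $\varepsilon>0$ and a neighborhood $\Omega$ of $[0,1]$ such that*
$$|Y(\rho,s)|\le e^{-\varepsilon Ns^2+o(N)}$$
*uniformly for $\rho\in\Omega$ and $s\ge-1$, and also for $|\rho|\le\varepsilon$ and $s\in\mathbb R$.*

*Proof.* Cauchy's estimate on the unit torus gives $|Y|\le\exp\{O(N)-\kappa N(s^2-O(|s|))\}$ for $|\rho|\le2$. So we may assume that $|s|\le s_0$, where $s_0=O(\kappa^{-1/2})$.

We will first treat *real parameters*, by which we mean $\rho\in[0,1]$ and $s\ge-1$, or $\rho=0$ and any real $s$. For real parameters and $|x|=1$,
$$|s-\rho(x-1)|^2+(1-\theta)|x-1|^2\gtrsim s^2+|x-1|^2.\tag{8.1.1}$$
Indeed, if $s\ge-1$, then $|1+s-x|$ is at least $|s|$ and at least $|x-1|/2$. It differs from $|s-\rho(x-1)|$ by at most $(1-\rho)|x-1|$. The case $\rho=0$ is clear.

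*Step 1: merging the light lines.* Cauchy's estimate loses the factor $\tau_u^{-1}$ at each line. This is too much for lines with small sums, so we treat them separately.

Let $T\to\infty$ slowly. A column is *light* if $c_j\le T$. In Case A, a row is *light* if $r_i\le T$; in Case B, no row is light. We choose $T$ so that $T^3w_u=o(1)$ for every line $u$ that crosses a light line. By Lemma 3.1(2), $\tau_u^{-1}=e^{o(d_u)}$ if $d_u>T$. For a light line, Poisson approximation gives
$$\tau_u=(1+o(1))\,d_u^{d_u}e^{-d_u}/d_u!.$$

Let $e=(i,j)$ lie in a light line. Then $p_e=o(1)$, and both $q_{i,e}$ and $q_{j,e}$ equal $(1+o(1))p_e$. By (5.3), $p_e=(1+o(1))\xi_i\eta_j$. Summing along light lines, we see that $p_e=(1+o(1))\hat\xi_i\hat\eta_j$, where $\hat\xi_i$ is exactly proportional to $r_i$ on light rows and $\hat\eta_j$ is exactly proportional to $c_j$ on light columns. For these cells, put
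$$\hat J_e=\exp\bigl\{\hat\xi_i\hat\eta_j\bigl[(x_i-1)+(x_j-1)+\theta(x_i-1)(x_j-1)\bigr]\bigr\}.$$
For all other cells, put $\hat J_e=J_e$. Then $\prod_eJ_e=\mathcal E\prod_e\hat J_e$, where the series $\mathcal E=\sum_a\mathcal E_ax^a$ satisfies
$$\sum_a|\mathcal E_a|\gamma^{|a|}\le\prod_e(1+o(p_e))=e^{o(N)}\quad\text{for every fixed }\gamma.\tag{8.1.2}$$

The function
$$\mathcal G=e^{-\kappa N(s-\rho\zeta_1)(s-\rho\zeta_2)}\prod_e\hat J_e$$
depends on the variables of the light columns only through their average $\sum c_jx_j/N'$, where $N'=\sum c_j$ and both sums run over light columns. The same holds for light rows.

For any entire function $F$, the coefficient of $\prod x_j^{c_j-a_j}$ in $F(\sum c_jx_j/N')$ is a Taylor coefficient of $F$ times a multinomial probability. Since $N'(N'-1)\cdots(N'-|a|+1)\ge(N'/e)^{|a|}$, this probability is at most
$$e^{|a|}N'!\prod_j\frac{(c_j/N')^{c_j}}{c_j!}\le e^{|a|+o(N)}\prod_j\tau_j,$$
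with the products taken over light columns. The factor $e^{|a|}$ is absorbed by (8.1.2). So, at the cost of a factor $e^{o(N)}$, the operation $\tau_u^{-1}[x_u^{d_u}]$ may be replaced by the maximum over $|x_u|=1$, for all lines that are light or have $d_u>T$.

*Step 2: Case A.* Here Step 1 gives $|Y|\le e^{o(N)}\max|\mathcal G|$, with the maximum over the unit torus. Fix a cell $e=(i,j)$, and write $x=x_i$, $x'=x_j$ and $\phi(x)=1-p_e+p_ex$. By Lemma 3.2, $\hat J_e=J^0+o(p_e)$ on the torus, where
$$J^0=\phi(x)\phi(x')+\theta v_e(x-1)(x'-1)=(1-\theta)\phi(x)\phi(x')+\theta\phi(xx').$$
The exponential factor of $\mathcal G$ is the product over cells of $e^{-\kappa Nw_iw_jaa'}$, where $a=s-\rho(x-1)$ and $a'=s-\rho(x'-1)$.

We have $|\phi(x)|^2=1-v_e|x-1|^2$. So for real parameters,
$$|J^0|\le1-\varepsilon p_e\bigl[(1-\theta)(|x-1|^2+|x'-1|^2)+|xx'-1|^2\bigr],$$
$$2\operatorname{Re}(aa')=|a|^2+|a'|^2-\theta|xx'-1|^2.$$
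For small $\kappa$, these relations and (8.1.1) give
$$\bigl|J^0e^{-\kappa Nw_iw_jaa'}\bigr|\le\exp\bigl\{-\varepsilon\kappa p_e(s^2+|x-1|^2+|x'-1|^2)\bigr\}.$$
A complex change of $\rho$ by $\epsilon$ changes the left side by $O\bigl(|\epsilon|p_e(s^2+|x-1|^2+|x'-1|^2)\bigr)$. So the bound persists in a fixed neighborhood, with a smaller $\varepsilon$. Multiplying over all cells proves the lemma in Case A.

*Step 3: Case B.* We put the column variables on the unit circle and extract the coefficients in the row variables exactly. The function $\mathcal G$ is a product over rows. Consider one row, with sum $r$, normalized weights $b_j\asymp w_j$ and expectations $p_j$. Put
$$a=s-\rho\zeta_2,\qquad\lambda=\kappa r\rho a,\qquad\Phi_l=\mathbf E\prod_j\bigl(1+(p_j+\theta(X_j-p_j))(x_j-1)\bigr),$$
where $X$ has $l$ ones and weights $b$. By Lemma 3.2, $q_{j,e}=(1+o(1))p_e$. So the coefficient of $x_i^r$ in the factor of this row, divided by $\tau_i$, equals $F+o(1)$, where
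$$F=e^{-\kappa rsa-\lambda}\sum_{l=0}^r\frac{\lambda^l}{l!}\frac{e_{r-l}(b)}{e_r(b)}\Phi_{r-l}.$$
The lower coefficients are bounded, and their contribution is absorbed by (8.1.2). It therefore suffices to prove that $|F|\le e^{-\varepsilon s^2}$.

Let $D=\sum_jw_j|x_j-1|^2$. As functions of $s$ and the numbers $x_j-1$, both $F$ and $\Phi_r$ are analytic. They are bounded where $|s|+\sum_j w_j|x_j-1|$ and $\rho$ are bounded. Their constant and linear terms do not depend on $\rho$. Hence Cauchy's estimate gives
$$\partial_\rho F=O(s^2+D),\qquad\partial_\theta\Phi_r=O(D).\tag{8.1.3}$$
So it is enough to show that $|F|\le e^{-\varepsilon\kappa(s^2+D)}$ for real parameters. In what follows the constants do not depend on $\kappa$.

Write $\sum_jw_jx_j=\chi\omega$ with $\chi\ge0$ and $|\omega|=1$, and let $\Theta=1-\chi^2+(1-\theta)D$. We claim that
$$|\Phi_r|\le1-\varepsilon\Theta,\qquad\Phi_l=\omega^l+O(\sqrt\Theta)\quad\text{for } l=r-1,\,r.\tag{8.1.4}$$
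The second estimate follows from $\sum_jw_j|x_j-\omega|^2=2(1-\chi)$, because replacing $\theta$ by 1 changes $\Phi_l$ by $O((1-\theta)\sqrt D)$.

For the first estimate, note that $\tilde p=p_j+\theta(X_j-p_j)$ satisfies $\tilde p(1-\tilde p)\ge(1-\theta)v_j$. This gives $|\Phi_r|\le1-\varepsilon(1-\theta)D$. For $\theta=1$, the number $1-|\Phi_r|^2$ is the variance of $\prod_j x_j^{X_j}$. Choose one of the $r$ ones of $X$ uniformly at random, and condition on the positions of the others. The expected conditional variance is at least
$$\frac1{2r\sum_j b_j}\sum_{j\ne k}b_k\Pr\{X_j=1,X_k=0\}\,|x_j-x_k|^2\gtrsim\sum_{j,k}w_jw_k|x_j-x_k|^2=2(1-\chi^2).$$
By (8.1.3), for every $\theta\in[0,1]$ we get $|\Phi_r|\le1-\varepsilon(1-\chi^2)+O((1-\theta)D)$. A convex combination of our two bounds on $|\Phi_r|$ proves (8.1.4).

For small $\kappa$ we have $|\lambda|\le1$. Since $e_{r-1}(b)=e_r(b)$,
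$$F=e^{-\kappa rsa}\bigl(\Phi_r+\lambda(\Phi_{r-1}-\Phi_r)+O(|\lambda|^2)\bigr).$$
By (8.1.4), $\rho(\Phi_{r-1}-\Phi_r)=(s-\bar a)\Phi_r+O(\sqrt\Theta)$. Therefore, for small $\kappa$,
$$\ln|F|\le-\varepsilon\Theta-\kappa r|a|^2+O\bigl(\kappa|a|\sqrt\Theta+\kappa^2|a|^2\bigr)\le-\varepsilon'\kappa(\Theta+|a|^2)$$
with a constant $\varepsilon'>0$. Finally, (8.1.1) with $x=\omega$ gives $\Theta+|a|^2\gtrsim s^2+D$. ∎

## 9. Proofs of Theorem 1.3 and Corollary 1.4

**(9.1) Proof of Theorem 1.3.** The estimates $V\asymp N$ and $\Delta\asymp1$ follow from Lemmas 1.2 and 7.1.

Suppose that the error bound fails. Then there is a sequence of $\delta$-tame margins with $N\to\infty$ and $N|\epsilon|\to\infty$. Passing to a subsequence, we may assume that it falls under Case A or Case B. We fix $\kappa$ and a convex neighborhood $\Omega$ of $[0,1]$ for which Lemmas 7.1, 7.2 and 8.1 hold.

By Lemma 7.2, there is a constant $\eta>0$ such that $\sum_{1\le k\le\eta N}|T_k|=O(1/N)$ on $\Omega$. Let $\widehat W(\rho)$ be the right side of (7.0), with the sum restricted to $k\le\eta N$. This function is analytic and $O(\sqrt N)$ on $\Omega$. By Lemma 7.1,
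$$\widehat W(1)=\sqrt{2\pi V/\Delta}\,\bigl(1+O(1/N)\bigr).$$

The difference $W^*-\widehat W$ vanishes at 0 to order at least $\eta N$. By Lemma 8.1, it is at most $e^{o(N)}$ in absolute value on a fixed disc around 0. By the Schwarz lemma, it is at most $e^{-\varepsilon N}$ on the disc of half the radius. On that disc, Lemma 8.1 also gives $|W-W^*|\le e^{-\varepsilon N}$.

Thus $W-\widehat W$ is exponentially small on a fixed disc. By Lemma 8.1 again, it is at most $e^{o(N)}$ on all of $\Omega$. The two-constants theorem now gives $|W(1)-\widehat W(1)|\le e^{-\varepsilon N}$. By Lemma 6.1, $\epsilon=O(1/N)$ along our sequence, which is a contradiction. ∎

**(9.2) Proof of Corollary 1.4.** Exchanging zeros and ones if necessary, we may assume that $\lambda=N/mn\le1/2$. The margins are then $\frac12$-tame, and we may assume that $N$ is large. By symmetry, $p_{ij}=\lambda$ for all $i,j$. So
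$$\beta=\binom nr^m\binom mc^ne^{-mnH(\lambda)},\qquad V=mn\lambda(1-\lambda).$$
The matrices $K_1$ and $K_2$ move to a uniformly chosen other cell of the same row and of the same column, respectively. They commute, and multiplying their eigenvalues gives
$$\Delta=\Bigl(\frac m{m-1}\Bigr)^{m-1}\Bigl(\frac n{n-1}\Bigr)^{n-1}\Bigl(1-\frac1{(m-1)(n-1)}\Bigr)^{(m-1)(n-1)}.$$
The last factor is $e^{-1+O(1/N)}$. By Stirling's formula,
$$\binom{mn}N=\frac{e^{mnH(\lambda)+O(1/N)}}{\sqrt{2\pi V}}.$$
The corollary now follows from Theorem 1.3. ∎
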